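\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pr}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Sharp bounds on edge currents for Iwatsuka Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider magnetic Schr\"odinger operators in the plane whose field depends only on $x$ and passes from a value $b_->0$ to a larger value $b_+$. For the magnetic step we determine the derivative of every band function, at every momentum, up to constants that depend only on an upper bound for $b_+/b_-$. The same two-sided estimate holds for thin interfaces, which need not be monotone or continuous. For monotone interfaces of any fixed width we obtain a lower bound that is uniform in the band index. These estimates give the optimal size of the edge current at all energies, including those where bands overlap. They improve the lower bound of Hislop and Soccorsi, which is restricted to separated bands and is cubic in the distance to the Landau levels. We also exhibit a nonconstant analytic periodic field whose second band is flat, so that it carries no current. This disproves a conjecture of Cycon, Froese, Kirsch and Simon.
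\end{abstract}

\maketitle
\tableofcontents

\noindent{\bf Mathematics Subject Classification:} 35J10, 81Q10, 34L15.\\
{\bf Keywords:} Iwatsuka Hamiltonian, edge currents, band functions, flat bands.

\section{Introduction: The size of the current along a magnetic interface}

A charged particle in a constant magnetic field moves on a circle. If the strength of the field changes across a line, the circles no longer close and the particle drifts along that line. The quantum counterpart of this drift is an edge current, similar to the boundary currents of quantum Hall systems. Iwatsuka \cite{Iw} proved that such a change produces absolutely continuous spectrum. M\u{a}ntoiu and Purice \cite{MP} studied the propagation, and Dombrowski, Germinet and Raikov \cite{DGR} proved that the associated conductance is quantized. This article is concerned with the size of the current.

Let $0<b_-<b_+$ and $r:=b_+/b_-$. Let $b:\R\to[b_-,b_+]$ be measurable, with $b(x)\to b_\pm$ as $x\to\pm\infty$. The Hamiltonian on $L^2(\R^2)$ is
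\begin{equation}\label{H}
H=p_x^2+(p_y-\beta(x))^2,\qquad \beta(x)=\int_0^x b(t)\,dt .
\end{equation}
If $b(x)=b_\pm$ for $\pm x>\epsilon$, with $\epsilon\ge0$, we measure the width of the interface by $\Lambda:=\int_{-\epsilon}^{\epsilon}b(t)\,dt$. If there is no such $\epsilon$, we put $\Lambda=\infty$. The \emph{magnetic step} is the case $\Lambda=0$.

The current carried by a state $\varphi$ is $J_y(\varphi):=\langle(p_y-\beta)\varphi,\varphi\rangle$. It is governed by the derivatives of the band functions $\omega_j(k)$, $j\ge1$. We write $m:=2j-1$ throughout. Then $\omega_j$ takes its values between the Landau levels $mb_-$ and $mb_+$, and we set
\[
d_j(k):=\min\{\omega_j(k)-mb_-,\ mb_+-\omega_j(k)\}.
\]
For the step, Hislop and Soccorsi \cite[Proposition 3.1, Theorem 4.1]{HS} proved that
\begin{equation}\label{HSbound}
\omega_j'(k)\ge c_j\,\delta^3\,\frac{r-1}{r^3}\,b_-^{1/2}
\quad\text{if }\ \omega_j(k)\in\Delta_j:=\big((m+\delta)b_-,(m-\delta)b_+\big),
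\end{equation}
and deduced a bound of the same form for the current of states with energy in $\Delta_j$. They assume $r^2\le(2j+1)/(2j-1)$. This forces $r\le\sqrt3$ and leaves finitely many bands, all separated from one another. They also treat $\Lambda>0$ by perturbation, when $\Lambda$ and the energy interval are small enough.

We find the true order of $\omega_j'$ and remove the restriction linking $j$ and $r$. For $s>0$ and real $m\ge1$ let
\begin{equation}\label{lambda}
L(s):=\log(e+1/s),\qquad
\lambda_m(s):=\frac{(1+s)^{2/3}}{m^{1/6}L(s)^{1/3}+L(s)^{1/2}},
\end{equation}
and for $d>0$ define the momentum scale
\[
\ell_m(d):=b_-^{1/2}\,\lambda_m\Big(\frac{d}{b_+-b_-}\Big).
\]
Our main result is Theorem \ref{main}. For the step it says that $\omega_j'(k)$ is comparable to $d/\ell_m(d)$, where $d=d_j(k)$. Explicitly, with $L=L(d/(b_+-b_-))$,
\begin{equation}\label{law}
b_-^{1/2}\,\omega_j'(k)\asymp
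\begin{cases}
d\,\big(m^{1/6}L^{1/3}+L^{1/2}\big), & d\le b_+-b_-,\\[2pt]
m^{1/6}(b_+-b_-)^{2/3}\,d^{1/3}, & d\ge b_+-b_-.
\end{cases}
\end{equation}
This holds for all $j\ge1$, all $k\in\R$ and all $r\in(1,r_0]$. Here $r_0$ is arbitrary, and the constants depend on $r_0$ alone. The same law holds for thin interfaces. For a monotone interface of any fixed width, $\omega_j'$ is bounded below by a constant times $d/(\Lambda+\ell_m(d))$, uniformly in $j$. Theorem \ref{current} converts these estimates into two-sided bounds on the edge current, whether or not the bands overlap. We do not compute the constants, and we do not revisit the localization and perturbation results of \cite{HS}.

\subsection{Relation to threshold asymptotics and to flat bands}

Work after \cite{HS} has described a fixed band of a fixed field as $k\to\pm\infty$. Hislop, Popoff, Raymond and Sundqvist \cite{HPRS} treated piecewise constant fields by means of special functions. Miranda and Popoff treated increasing fields that approach their limits like a power \cite{MiP1}, and regular increasing fields that are constant on a half-line \cite{MiP2}. In the latter case they indicate that $\omega_j'$ is of order $d|\log d|^{1/2}$ as $d\to0$; see \cite{HPS} for the half-plane. So this limiting case of \eqref{law} is not new. To our knowledge, what is new is an estimate across the whole band that is uniform in $j$, in the profile $b$, and as $r\to1$. The two regimes with exponent $1/3$ in \eqref{law} cannot be seen in asymptotics at fixed $j$ and $r$.

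The function $W$ on which our proof rests goes back to Iwatsuka \cite{Iw}, and versions of the formulas \eqref{gmon} and \eqref{gstrip} appear in \cite{MP,HS}. We estimate $W$ by the classical methods of Sonin and Liouville--Green \cite{Ol,Sz}, arranged so as to require no derivative of $b$. We then recover the distance to the Landau levels by integrating in $k$. This replaces the expansion in Hermite functions used in \cite{HS}, which is the source of the restriction on $j$.

One may ask whether every nonconstant field produces a current in each band. It was conjectured in \cite[Section 6.5]{CFKS} that $H$ has purely absolutely continuous spectrum whenever $b$ is nonconstant. Many cases are known \cite{Iw,MP,EK,Tu,Ma}, and the conjecture is listed as open in \cite{MiP2,Ma}. Theorem \ref{flat} gives a counterexample. It comes from a terminating chain of Laplace transformations, an idea due to Novikov and Veselov \cite{NV}. Danilov \cite{Da} used such chains, and an equation of the same form as our \eqref{ode}, to produce eigenvalues for a constant magnetic field with a periodic electric potential. Our example has no electric potential.

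\subsection{Contents}

Section 2 introduces $W$ and expresses $\omega_j'$ through it. Section 3 contains the uniform estimates on the eigenfunctions. The main theorem is proved in Section 4 and applied to edge currents in Section 5. The flat band is constructed in Section 6.

\subsection{Notation}

We fix $r_0>1$ and $M\ge1$ and assume $r\le r_0$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $r_0$ and $M$, and $A\asymp B$ if $A\lesssim B\lesssim A$. We put $t_+=\max\{t,0\}$. The spectral projection of $H$ for a set $\Delta$ is $\mathbb P(\Delta)$.

A dilation divides energies by $b_-$, and divides momenta, velocities and $\Lambda$ by $b_-^{1/2}$. We therefore take $b_-=1$ and $b_+=r$ in all lemmas, propositions and proofs of Sections 2--5. We abbreviate
\[
a:=m^{1/6}\ge1,\qquad \kappa:=1-1/r .
\]

\section{Preliminary analysis of the fiber operators}

The Fourier transform in $y$ decomposes $H$ into the operators $h(k)=p_x^2+(\beta(x)-k)^2$ on $L^2(\R)$. They have compact resolvent and simple eigenvalues $\omega_1(k)<\omega_2(k)<\cdots$, analytic in $k$. We choose real normalized eigenfunctions $\psi_j(\cdot,k)$. Let $x_k$ be defined by $\beta(x_k)=k$. In the variable $t=x-x_k$ the potential lies between $t^2$ and $r^2t^2$, and it converges pointwise to $b_\pm^2t^2$ as $k\to\pm\infty$. The min-max principle and the resulting norm resolvent convergence give the well-known facts \cite{Iw,MP,HS}
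\begin{equation}\label{limits}
m\le\omega_j(k)\le rm,\qquad \omega_j(-\infty)=m,\qquad \omega_j(+\infty)=rm .
\end{equation}

\subsection{The flux coordinate}

We use $\xi=\beta(x)$ as coordinate and denote $\partial_\xi$ by a dot. If $\Lambda<\infty$, we add a constant to $\beta$ so that the interface is $0\le\xi\le\Lambda$; this only translates $k$. Put
\[
v:=\xi-k,\qquad \tau(\xi):=1/b(x)\in[1/r,1],\qquad\text{so that } dx=\tau\,d\xi .
\]
Let $E>0$ and let $\psi\ne0$ be a real solution of $-\psi''+v^2\psi=E\psi$. We write $u$ and $w$ for $\psi$ and $\psi'$ as functions of $\xi$, and define
\[
W:=w^2+(E-v^2)u^2 .
\]
These functions are locally Lipschitz, and
\begin{equation}\label{system}
\dot u=\tau w,\qquad \dot w=\tau(v^2-E)u,\qquad \dot W=-2vu^2 .
\end{equation}
The argument displayed in $W(\cdot)$ is always $\xi$. Thus $W(k)$ is the value at $v=0$.

If $\psi$ is square integrable at $+\infty$, then $uw<0$ for $v>\sqrt E$, and $u$ and $w$ decay faster than any exponential. Hence $W(\xi)=\int_\xi^\infty2vu^2\,d\xi'$ is positive and decreasing for $v\ge0$. The mirror statements hold at $-\infty$. In particular, for an eigenfunction, $W$ is positive on $\R$ and has its maximum at $\xi=k$.

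\begin{lemma}\label{lem-half}
If $\psi$ is square integrable at $\pm\infty$, then
\begin{equation}\label{half}
W(\xi)\ge\Big(1-\frac{v^2}{E}\Big)W(k)\ \text{ for }\pm v\ge0,
\qquad \int_{\pm v>0}u^2\,d\xi\le\frac{W(k)}{\sqrt E}.
\end{equation}
\end{lemma}

\begin{proof}
We take the upper sign. For $0\le v<\sqrt E$, the derivative of $W/(E-v^2)$ is $2vw^2/(E-v^2)^2\ge0$. This gives the first inequality, which is trivial for larger $v$. Since $W\ge(E-v^2)u^2$, we also have
\[
\frac{d}{d\xi}\frac{W}{\sqrt E+v}\le-\frac{2vu^2}{\sqrt E+v}-\frac{(\sqrt E-v)u^2}{\sqrt E+v}=-u^2
\]
for $v\ge0$. Integration gives the second inequality.
\end{proof}

From now until the end of Section 4 we take $\psi=\psi_j(\cdot,k)$ and $E=\omega_j(k)$, so that $\sqrt E\asymp\sqrt m=a^3$. The Feynman--Hellmann formula reads
\begin{equation}\label{FH}
\omega_j'(k)=-2\int_\R v\psi^2\,dx=\int_\R\tau\dot W\,d\xi .
\end{equation}

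\begin{lemma}\label{lem-norm}
We have $W(k)\asymp\sqrt m$ and $|\omega_j'(k)|\le2\sigma\sqrt E$, where $\sigma:=\sqrt{r/(r+1)}<1$.
\end{lemma}

\begin{proof}
By \eqref{half}, $1=\int\tau u^2d\xi\le2W(k)/\sqrt E$. An integration by parts gives $\int Wd\xi=2\int v^2u^2d\xi$, and this number lies between $2\|v\psi\|^2$ and $2r\|v\psi\|^2$. Since $\|\psi'\|^2+\|v\psi\|^2=E$, the first inequality in \eqref{half} yields $\frac43\sqrt E\,W(k)\le2rE$. This proves the first claim. Next,
\[
2\|\psi'\|^2=\int W\,dx\ge r^{-1}\int W\,d\xi\ge2r^{-1}\|v\psi\|^2 .
\]
Thus $\|v\psi\|^2\le\sigma^2E$, and the second claim follows from \eqref{FH}.
\end{proof}

\subsection{Positivity of the velocity}

Write $\tau=1-\kappa\chi$, so that $0\le\chi\le1$, $\chi(-\infty)=0$ and $\chi(+\infty)=1$. By \eqref{FH},
\[
g(k):=\omega_j'(k)/\kappa=-\int\chi\dot W\,d\xi .
\]
If $b$ is nondecreasing, then $d\chi$ is a probability measure, supported in $[0,\Lambda]$ when $\Lambda<\infty$, and
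\begin{equation}\label{gmon}
g=\int W\,d\chi .
\end{equation}
If $\Lambda<\infty$, then for any profile
\begin{equation}\label{gstrip}
g=W(\Lambda)+\int_0^\Lambda2\chi vu^2\,d\xi=W(0)-\int_0^\Lambda2(1-\chi)vu^2\,d\xi .
\end{equation}
The two expressions in \eqref{gstrip} are mirror images of each other.

\begin{lemma}\label{lem-pos}
If $2\Lambda^2\le m$, then $W(k)/2\le g(k)\le W(k)$ for $0\le k\le\Lambda$. If $2\Lambda^2\le m$, or if $b$ is nondecreasing, then $g>0$ on $\R$.
\end{lemma}

\begin{proof}
Let $0\le k\le\Lambda$, and split the first integral in \eqref{gstrip} at $\xi=k$. Since $0\le\chi\le1$, we get $W(\Lambda)+W(0)-W(k)\le g\le W(k)$. By \eqref{half}, the left side is at least $(1-\Lambda^2/E)W(k)\ge W(k)/2$. For $k\le0$ we have $g\ge W(\Lambda)>0$, and for $k\ge\Lambda$ we have $g\ge W(0)>0$. The monotone case follows from \eqref{gmon}.
\end{proof}

\section{Uniform estimates on the eigenfunctions}

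In this section we assume that $b$ is nondecreasing or that $\Lambda\le M/a$. In the first case we put $\tau_0=\tau$. In the second we put $\tau_0=1$ for $\xi<0$ and $\tau_0=1/r$ for $\xi>0$. In both cases $\tau_0$ is monotone, takes values in $[1/r,1]$, and differs from $\tau$ on a set of measure at most $M/a$. The direction of the monotonicity is never used, so all statements have mirror images. We define
\[
p:=(E-v^2)_+^{1/2},\qquad q:=(v^2-E)_+^{1/2},\qquad S(\xi):=\Big|\int_k^\xi\tau q\,d\xi'\Big| .
\]

\subsection{Dependence on the position}

\begin{pr}\label{pr-W}
For all $j$, $k$ and $\xi$,
\begin{equation}\label{West}
W\asymp
\begin{cases}
a+p, & |v|\le\sqrt E,\\
|v|\,(a+q)^{-2}e^{-2S}, & |v|\ge\sqrt E.
\end{cases}
\end{equation}
Moreover $|v|u^2\asymp qW$ wherever $q\ge a$.
\end{pr}

\begin{proof}
We take $v\ge0$ and consider three regions.

1. \emph{The region $p^2\ge ra^2$}, which may be empty. Put $F=W/p$. By \eqref{system},
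\[
\dot F=\frac{v}{p^3}(w^2-p^2u^2),\qquad \frac{d}{d\xi}(uw)=\tau(w^2-p^2u^2).
\]
Let $\eta=v/(\tau_0p^3)$ and $I=F-\eta uw$. The function $v/p^3$ is increasing and at most $1/r$. Hence $0\le\eta\le1$, and the total variation of $\eta$ is at most $2$. Since $|uw|\le F/2$, we have $F/2\le I\le3F/2$. As measures,
\[
dI=-uw\,d\eta+\Big(1-\frac{\tau}{\tau_0}\Big)\frac{v}{p^3}(w^2-p^2u^2)\,d\xi .
\]
Using $|w^2-p^2u^2|\le W$ and $v/p^2\le a$, we obtain
\[
F^{-1}|dI|\le\tfrac12|d\eta|+ra\,\mathbf 1_{\{\tau\ne\tau_0\}}\,d\xi .
\]
The function $F$ is continuous, and $I\ge F/2$ on both sides of any jump. So the total variation of $\log I$ is at most $2\int F^{-1}|dI|\le2+2rM$. At $v=0$ we have $I=W(k)/\sqrt E\asymp1$ by Lemma \ref{lem-norm}. Thus $W\asymp p$ in this region.

2. \emph{The region $q\ge a$.} Here $v\le\sqrt E+q\lesssim q^3$. Put $\gamma=-w/u>0$. Since $W=(\gamma^2-q^2)u^2>0$, we have $\gamma>q$. By \eqref{system},
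\begin{equation}\label{forb}
-\frac{d}{d\xi}\frac{vu^2}{q}=\Big(\frac{2\tau\gamma v}{q}+\frac{E}{q^3}\Big)u^2 .
\end{equation}
The right side is at least $2vu^2/r$. Integrating to $+\infty$ gives $W\le rvu^2/q$, that is, $\gamma^2-q^2\le rv/q$. Therefore
\[
\gamma\asymp q,\qquad 0<\gamma-q\lesssim v/q^2 .
\]
As $E/q^3\lesssim\sqrt E\le v$, the right side of \eqref{forb} is also $\lesssim vu^2$. Hence $W\asymp vu^2/q$, which is the last claim of the proposition.

Next, $\gamma u^2=-uw$ satisfies
\[
\frac{d}{d\xi}\log(\gamma u^2)=-2\tau q-\tau\frac{(\gamma-q)^2}{\gamma}.
\]
Since $v\,dv=q\,dq$, the integral of the last term over the region is bounded by a constant times
\[
\int v^2q^{-5}\,dv\le\int_a^\infty(\sqrt E+q)\,q^{-4}\,dq\lesssim1 .
\]
Let $\xi_1$ be the point where $q=a$. There $v-\sqrt E\le a^2/\sqrt E\le1/a$, so $S(\xi_1)\le1$. We conclude that
\begin{equation}\label{tail}
qu^2\asymp a\,u(\xi_1)^2e^{-2S},\qquad W\asymp a\,u(\xi_1)^2\,vq^{-2}e^{-2S}.
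\end{equation}

3. \emph{The region $-ra^2\le v^2-E\le a^2$.} Here $|v-\sqrt E|\le r/a$. The function $N=w^2+a^2u^2$ satisfies
\[
|\dot N|=2\tau|uw|\,|v^2-E+a^2|\le(r+1)aN ,
\]
so it varies by a bounded factor on this interval. At the left endpoint, either $p^2=ra^2$, or $v=0$ and $a^2\le E\le ra^2$. In both cases $N\asymp W\asymp a$, by Step 1 or by Lemma \ref{lem-norm}. At the right endpoint $\xi_1$ we have $\gamma\asymp a$, hence $u(\xi_1)^2\asymp N/a^2\asymp1/a$.

Now \eqref{tail} gives \eqref{West} for $q\ge a$, and in particular $W(\xi_1)\asymp a$. Since $W$ is monotone, $W\asymp a$ on the whole third region. The right side of \eqref{West} is also $\asymp a$ there.
\end{proof}

\subsection{Dependence on the momentum}

We first record some properties of $\lambda_m$. Since $sL'(s)/L(s)=-1/((1+es)L(s))$,
\[
0<\frac{s\lambda_m'(s)}{\lambda_m(s)}\le\frac{2s}{3(1+s)}+\frac1{2(1+s)}\le\frac23 .
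\]
Thus $\lambda_m(s)$ and $\Phi_m(s):=s/\lambda_m(s)$ are increasing. Both change by a bounded factor when $s$ or $m$ does. Also $\Phi_m(m)\asymp\sqrt m$, and
\begin{equation}\label{qconc}
\Phi_m(t)\le(1+t/s)\,\Phi_m(s)\qquad(s,t>0).
\end{equation}

We now fix $\xi$ and let $k$ vary in $(-\infty,\xi]$. The signed distance from $\xi$ to the right turning point is
\[
z:=k+\sqrt{\omega_j(k)}-\xi=\sqrt E-v .
\]
By Lemma \ref{lem-norm}, $1-\sigma\le\partial_kz\le2$. We define
\[
\rho(z):=
\begin{cases}
z+1/a,& z\ge0,\\
\big(a(1+a|z|)^{1/2}+|z|\big)^{-1},& z\le0 .
\end{cases}
\]
This function is continuous, and differentiation for $z\ne0$ gives
\begin{equation}\label{rho}
0<\rho'\le\tfrac32,\qquad \rho'/\rho\le\tfrac32a .
\end{equation}
Finally, displaying the momentum as a second argument, we put
\[
G(\xi):=\int_{-\infty}^kW(\xi;k')\,dk' .
\]

\begin{pr}\label{pr-G}
For $k\le\xi$ we have
\begin{equation}\label{Gest}
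G\asymp\rho(z)\,W,\qquad\lambda_m(G)\asymp\rho(z),\qquad W\asymp\Phi_m(G).
\end{equation}
If in addition $q\ge a$, then
\begin{equation}\label{Gest2}
\int_{-\infty}^k(vu^2)(\xi;k')\,dk'\asymp\rho(z)\,vu^2 .
\end{equation}
\end{pr}

\begin{proof}
The third estimate in \eqref{Gest} follows from the first two.

1. \emph{The case $q\ge a$.} Here $z<0$ and $q^2=|z|(2\sqrt E+|z|)$, so $\rho(z)\asymp1/q$. The function $\sqrt{v^2-E}$ is increasing and concave in $v$, whence
\[
S\asymp q|z|\asymp q^3/v\gtrsim1 .
\]
Since $v\asymp a^3+q$, we get $q^3\asymp(a^3+q)S$. Together with Proposition \ref{pr-W}, this gives
\begin{equation}\label{qS}
q\asymp aS^{1/3}+S^{1/2},\qquad W\asymp q\,\frac{e^{-2S}}{S},\qquad vu^2\asymp q^2\,\frac{e^{-2S}}{S}.
\end{equation}

At every point with $v>\sqrt E$, Lemma \ref{lem-norm} gives $-\partial_k(q^2)=2v+\omega_j'(k)\asymp v$. So the condition $q\ge a$ persists for all $k'\le k$. The integrand in the definition of $S$ is locally absolutely continuous in $k$, and therefore
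\[
-\partial_kS=\int_{k+\sqrt E}^{\xi}\tau\,\frac{2v+\omega_j'(k)}{2q}\,d\xi'
\asymp\int_{k+\sqrt E}^{\xi}\frac vq\,d\xi'=q .
\]
We may thus use $S$ in place of $k'$ as the variable of integration. By \eqref{qS},
\begin{gather*}
G\asymp\int_S^\infty\frac{e^{-2t}}{t}\,dt\asymp\frac{e^{-2S}}{S},\\
\int_{-\infty}^kvu^2\,dk'\asymp\int_S^\infty(at^{1/3}+t^{1/2})\frac{e^{-2t}}{t}\,dt\asymp q\,\frac{e^{-2S}}{S}.
\end{gather*}
This proves $G\asymp\rho W$ and \eqref{Gest2}. It also shows that $G\lesssim1$ and $L(G)\asymp S$. Hence $\lambda_m(G)\asymp1/q$, by \eqref{lambda} and \eqref{qS}.

2. \emph{The case $q\le a$.} Here $-1/a\le z\le\sqrt E$ and $p^2\asymp a^3z_+$. Proposition \ref{pr-W} and the definition of $\rho$ give
\[
W\asymp a(1+az_+)^{1/2},\qquad\rho(z)\asymp(1+az_+)/a .
\]
By Step 1, $G\asymp1$ at the momentum for which $q=a$. Integrating from there, with $\partial_kz\asymp1$, we find $G\asymp(1+az_+)^{3/2}\asymp\rho W$. Finally $G\gtrsim1$, so $\lambda_m(G)\asymp G^{2/3}/a\asymp\rho(z)$.
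\end{proof}

\section{Two-sided estimates on the derivative of the band functions}

We can now state the main result. The constants in it depend only on $r_0$ and $M$. They do not depend on $j$, $k$, $b_\pm$ or the profile $b$.

\begin{theorem}\label{main}
Let $1<b_+/b_-\le r_0$, $j\ge1$, $m=2j-1$ and $k\in\R$. In each of the following cases $d:=d_j(k)$ is positive, and we put $\ell:=\ell_m(d)$.
\begin{itemize}
\item[(i)] \emph{Steps and thin interfaces.} Suppose that $\Lambda\le Mm^{-1/6}b_-^{1/2}$, and that either $2\Lambda^2\le mb_-$ or $b$ is nondecreasing. Then
\[
\omega_j'(k)\asymp\frac d\ell .
\]
\item[(ii)] \emph{Monotone interfaces.} Suppose that $b$ is nondecreasing, with $\Lambda=\infty$ allowed. Then $\omega_j'(k)\lesssim d/\ell$. If moreover $2\Lambda^2\le mb_-$ or $\Lambda\le Mb_-^{1/2}$, then
\[
\omega_j'(k)\gtrsim\frac{d}{\Lambda+\ell}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
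1. \emph{Reduction.} By Lemma \ref{lem-pos}, $g>0$. By \eqref{limits},
\[
s_-:=\frac{\omega_j(k)-m}{\kappa}=\int_{-\infty}^kg,\qquad
s_+:=\frac{rm-\omega_j(k)}{\kappa}=\int_k^\infty g .
\]
So $s_-$ is increasing, $s_+$ is decreasing, both are positive, and $s_-+s_+=rm$. With $s=\min\{s_-,s_+\}$ we have $d=\kappa s$ and $\ell=\lambda_m(s/r)\asymp\lambda_m(s)$. Our task is to compare $g$ with $\Phi_m(s)$ and with $s/(\Lambda+\lambda_m(s))$.

2. \emph{Part {\rm(i)} for $k\le0$.} Let $\rho_0$ be the value of $\rho(z)$ at $\xi=0$. Since $\Lambda\le M/a$, \eqref{rho} shows that $\rho(z)\asymp\rho_0$ for all $\xi\in[0,\Lambda]$. By \eqref{gstrip} and integration in the momentum,
\begin{equation}\label{sand}
W(\Lambda)\le g\le W(0),\qquad G(\Lambda)\le s_-\le G(0).
\end{equation}
Since $\lambda_m$ is increasing, \eqref{Gest} gives $\lambda_m(s_-)\asymp\rho_0$. We claim that
\begin{equation}\label{claim}
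s_-\asymp\rho_0\,g .
\end{equation}

Suppose first that $q\le a$ at $\xi=0$. Then $z\ge-(M+1)/a$ on $[0,\Lambda]$. On this interval $q\lesssim a$ and $S\lesssim1$, so Proposition \ref{pr-W} gives $W\asymp a(1+az_+)^{1/2}$. Thus $W(\Lambda)\asymp W(0)$, and \eqref{claim} follows from \eqref{sand} and \eqref{Gest}.

Suppose next that $q\ge a$ at $\xi=0$, and hence on all of $[0,\Lambda]$. We integrate the first formula in \eqref{gstrip} over $k'\le k$. All terms are nonnegative, so \eqref{Gest} and \eqref{Gest2} give
\[
s_-=G(\Lambda)+\int_0^\Lambda2\chi\int_{-\infty}^kvu^2\,dk'\,d\xi\asymp\rho_0\,g .
\]
This proves \eqref{claim}. Consequently $g\asymp\Phi_m(s_-)$ for $k\le0$. The mirror argument gives $g\asymp\Phi_m(s_+)$ for $k\ge\Lambda$.

3. \emph{End of the proof of {\rm(i)}.} For $0\le k\le\Lambda$ we have $g\asymp\sqrt m$. If $2\Lambda^2\le m$, this follows from Lemmas \ref{lem-norm} and \ref{lem-pos}. Otherwise $b$ is nondecreasing, $m<2M^2$, and $|v|\le M$ on $[0,\Lambda]$. Then $W\asymp1$ there by Proposition \ref{pr-W}, and we use \eqref{gmon}.

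At $k=0$ we have $\rho_0\asymp\sqrt m$, so \eqref{claim} gives $s_-(0)\asymp m$. In the same way $s_+(\Lambda)\asymp m$. By monotonicity, $s_-\asymp m$ for $k\ge0$ and $s_+\asymp m$ for $k\le\Lambda$. Therefore $s\asymp s_-$ for $k\le0$, $s\asymp m$ for $0\le k\le\Lambda$, and $s\asymp s_+$ for $k\ge\Lambda$. In all three ranges $g\asymp\Phi_m(s)$.

4. \emph{The upper bound in {\rm(ii)}.} We have $W\lesssim\Phi_m(G)$ for every $\xi$ and $k$. For $k\le\xi$ this is \eqref{Gest}. For $k>\xi$, we have $W\lesssim\sqrt m$, while $G$ exceeds its value at $k=\xi$, which is $\asymp m$. By \eqref{gmon}, $s_-=\int G\,d\chi$. Hence \eqref{qconc} gives
\[
g\lesssim\int\Phi_m(G)\,d\chi\le\Phi_m(s_-)\int\Big(1+\frac G{s_-}\Big)d\chi=2\Phi_m(s_-).
\]
By symmetry $g\lesssim\Phi_m(s_+)$, and so $g\lesssim\Phi_m(s)$.

5. \emph{The lower bound in {\rm(ii)}.} If $2\Lambda^2>m$, then $\Lambda\le M$ and $m<2M^2$. In this case (i) applies with $M(2M^2)^{1/6}$ in place of $M$. So assume $2\Lambda^2\le m$.

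For $0\le k\le\Lambda$, Lemmas \ref{lem-norm} and \ref{lem-pos} give $g\gtrsim\sqrt m\gtrsim\Phi_m(s)$. Let $k\le0$. As in \eqref{sand}, $G(\Lambda)\le s_-$. By \eqref{rho} and \eqref{Gest}, at every $\xi\in[0,\Lambda]$ we have
\[
\rho(z)\lesssim\Lambda+\lambda_m(G(\Lambda))\le\Lambda+\lambda_m(s_-).
\]
It follows that
\[
s_-=\int G\,d\chi\asymp\int\rho(z)W\,d\chi\lesssim\big(\Lambda+\lambda_m(s_-)\big)\,g .
\]
The function $t/(\Lambda+\lambda_m(t))$ is increasing, so $g\gtrsim s/(\Lambda+\lambda_m(s))$. The case $k\ge\Lambda$ is symmetric.
\end{proof}

\begin{remark}
The term $\Lambda$ in (ii) cannot be dropped. Take $b_-=1$, fix $\Lambda>0$ and let $j$ be large. Consider the double step $d\chi=\vartheta\delta_0+(1-\vartheta)\delta_\Lambda$ with $\vartheta=(a\Lambda)^{-3/2}$, and choose $k$ so that $z=\Lambda/2$ at $\xi=0$. The proof of Proposition \ref{pr-G} gives
\[
W(0)\asymp a(a\Lambda)^{1/2},\quad G(0)\asymp(a\Lambda)^{3/2},\quad W(\Lambda)\lesssim1/\Lambda,\quad G(\Lambda)\lesssim1 .
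\]
Hence $g\asymp1/\Lambda$ and $s\asymp1$. Thus $\omega_j'(k)\asymp d/\Lambda$, whereas $\ell\asymp m^{-1/6}$ tends to zero.
\end{remark}

\section{Edge currents in overlapping bands}

When several bands meet an energy interval, the current may contain interference terms between them. We rule these out by an explicit gap estimate.

\subsection{Separation of the band functions}

\begin{lemma}\label{gap}
For every profile $b$, every $j\ge1$ and every $k\in\R$, we have $\omega_{j+1}(k)-\omega_j(k)\ge2\pi/5>1$.
\end{lemma}

\begin{proof}
Fix $k$. For $E\ge1$ let $\psi_\pm$ be nonzero real solutions that are square integrable at $\pm\infty$. Define Pr\"ufer angles $\theta_\pm$, continuous in $E$, by
\[
\big(\sqrt E\,\psi_\pm(x_k),\ \psi_\pm'(x_k)\big)=R_\pm(\sin\theta_\pm,\cos\theta_\pm).
\]
Then $R_\pm^2$ is the value $W(k)$ for the solution $\psi_\pm$. The standard identity $(\psi'\partial_E\psi-\psi\,\partial_E\psi')'=\psi^2$ gives
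\[
\partial_E\theta_\pm=\mp\frac{\sqrt E}{R_\pm^2}\int_{\pm(x-x_k)>0}\psi_\pm^2\,dx+\frac{\sin2\theta_\pm}{4E}.
\]
By Lemma \ref{lem-half} and $\tau\le1$, the first term has modulus at most $1$. So $\Theta=\theta_--\theta_+$ satisfies $|\partial_E\Theta|\le5/2$.

The eigenvalues of $h(k)$ are the energies at which $\Theta\in\pi\mathbb Z$. At such an energy the two sine terms cancel, so $\partial_E\Theta>0$. Hence $\Theta$ increases by exactly $\pi$ between consecutive eigenvalues, and the lemma follows.
\end{proof}

\subsection{The optimal lower bound on the current}

Let $\Delta\subset(b_-,\infty)$ be an open interval that meets the spectrum of $H$. We set
\begin{align*}
\mathcal J(\Delta)&:=\inf\{J_y(\varphi):\ \varphi=\mathbb P(\Delta)\varphi,\ \|\varphi\|=1\},\\
d_\Delta&:=\inf\{d_j(k):\ j\ge1,\ k\in\R,\ \omega_j(k)\in\Delta\}.
\end{align*}
Note that $d_\Delta$ is at least the distance from $\Delta$ to the Landau levels of $b_-$ and $b_+$.

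\begin{theorem}\label{current}
Let $1<b_+/b_-\le r_0$, $|\Delta|\le b_-$ and $d_\Delta>0$. Choose $E\in\Delta$ and put $\ell:=\ell_{E/b_-}(d_\Delta)$.
\begin{itemize}
\item[(i)] If the hypotheses of Theorem \ref{main}{\rm(i)} hold for every band that meets $\Delta$, as they always do for the step, then
\[
\mathcal J(\Delta)\asymp\frac{d_\Delta}{\ell}.
\]
\item[(ii)] If $b$ is nondecreasing and $\Lambda\le Mb_-^{1/2}$, then
\[
\frac{d_\Delta}{\Lambda+\ell}\lesssim\mathcal J(\Delta)\lesssim\frac{d_\Delta}{\ell}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
The partial Fourier transform of $\varphi=\mathbb P(\Delta)\varphi$ is a finite sum $\sum_jf_j(k)\psi_j(x,k)$, where $f_j$ is an arbitrary element of $L^2(\omega_j^{-1}(\Delta))$. By Lemma \ref{gap}, the open sets $\omega_j^{-1}(\Delta)$ are pairwise disjoint. So there are no cross terms, and \eqref{FH} gives
\begin{equation}\label{diag}
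J_y(\varphi)=\frac12\sum_j\int\omega_j'(k)|f_j(k)|^2\,dk .
\end{equation}
Hence $\mathcal J(\Delta)=\frac12\inf\{\omega_j'(k):\omega_j(k)\in\Delta\}$.

Since $\Delta\subset[E/2,2E]$, every band that meets $\Delta$ has $E/(2r)\le m\le2E$. Thus $\ell_m(d)\asymp\ell_E(d)$ for all $d>0$. The functions $d/\ell_E(d)$ and $d/(\Lambda+\ell_E(d))$ are continuous and increasing in $d$. The result now follows from Theorem \ref{main}.
\end{proof}

\begin{remark}
In the setting of \eqref{HSbound}, the interval $\Delta_j$ has length less than $m(r-1)b_-\le b_-$. It meets only the $j$th band, and $d_{\Delta_j}=\delta b_-$. So, with absolute constants,
\[
\mathcal J(\Delta_j)\asymp\frac{\delta\,b_-^{1/2}}{\lambda_m(\delta/(r-1))}
\gtrsim m^{1/6}\min\big\{\delta,\ \delta^{1/3}(r-1)^{2/3}\big\}\,b_-^{1/2}.
\]
Since $\delta<1/2$ and $r-1<1$ in that setting, this contains \cite[Theorem 4.1]{HS} and improves its dependence on $\delta$, $r$ and $j$. In the opposite regime, fix $r$ and let $E\to\infty$ with $d_\Delta$ comparable to $b_-$. Then the smallest current along a step is of order $b_-^{1/3}E^{1/6}$.
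\end{remark}

\begin{remark}
The restriction on $|\Delta|$ disappears after averaging in time. If $\varphi$ has bounded energy, the cross terms in $J_y(e^{-itH}\varphi)$ carry the factors $e^{it(\omega_j(k)-\omega_l(k))}$ with $j\ne l$. By Lemma \ref{gap} their time averages tend to zero. Hence $T^{-1}\int_0^TJ_y(e^{-itH}\varphi)\,dt$ converges, as $T\to\infty$, to the right side of \eqref{diag}, to which Theorem \ref{main} applies term by term.
\end{remark}

\section{A nonconstant magnetic field with a flat band}

The estimates above use the fact that the field has two different limits. We finish by showing that a nonconstant positive field without this property may have a band that carries no current at all. The operators $H$ and $h(k)$ are defined as before.

\begin{theorem}\label{flat}
There are nonconstant, positive, real analytic, periodic functions $b$, arbitrarily close to $1$ in the uniform norm, such that $\omega_2(k)=3$ for all $k\in\R$. For these fields, $3$ is an eigenvalue of $H$ of infinite multiplicity, and $J_y$ vanishes on the eigenspace.
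\end{theorem}

\begin{proof}
1. Let $0<t<\log(3/2)$, and let $\phi$ solve
\begin{equation}\label{ode}
\phi''=6(1-e^\phi),\qquad\phi(0)=t,\qquad\phi'(0)=0 .
\end{equation}
The energy $\frac12(\phi')^2+6(e^\phi-\phi)$ is conserved, and the potential $6(e^\phi-\phi)$ is strictly convex with its minimum at $0$. So $\phi$ is nonconstant, periodic and analytic, $\phi\le t$, and $\|\phi\|_\infty\to0$ as $t\to0$. We define
\[
b:=3-2e^\phi\ge3-2e^t>0 .
\]

2. For $k\in\R$ put $v=\beta-k$, so that $v'=b$, and let
\[
P:=v-\tfrac12\phi',\qquad\psi(x):=P(x)\exp\Big(-\int_0^xv(x')\,dx'\Big).
\]
Since $b$ is bounded below by a positive constant, $\psi$ has Gaussian decay. By \eqref{ode}, $P'=b-3(1-e^\phi)=e^\phi$, and so $P''=\phi'e^\phi$. Therefore
\begin{align*}
e^{\int_0^xv}\,(h(k)-3)\psi&=-P''+2vP'+(b-3)P\\
&=-\phi'e^\phi+2ve^\phi-2e^\phi\big(v-\tfrac12\phi'\big)=0 .
\end{align*}
Thus $3$ is an eigenvalue of $h(k)$. Since $P'=e^\phi$ is bounded below by a positive constant, $\psi$ has exactly one zero. By Sturm's oscillation theorem, $\omega_2(k)=3$.

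3. The eigenspace of $H$ at energy $3$ consists of the states with partial Fourier transform $f(k)\psi_2(x,k)$, where $f\in L^2(\R)$. By the Feynman--Hellmann formula, their current is $\frac12\int\omega_2'|f|^2dk=0$.
\end{proof}

\end{document}
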